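\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\CAT}{\mathrm{CAT}}

\begin{document}
\title{Six-Point Subsets of CAT(0) Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Gromov asked for a description of the finite metric spaces that embed isometrically into $\CAT(0)$ spaces. The answer is known for at most five points. We give the answer for six points. Specifically, we show that a six-point metric space embeds if and only if
$\sum_{i,j}\langle u_i,u_j\rangle\, d(i,j)^2\le 0$
whenever $u_1,\dots,u_6$ are vectors in the plane that sum to zero and each of them makes an acute angle with at most one other. It follows that every six-point space satisfying the octahedron comparison embeds into a $\CAT(0)$ space, which answers a question of Lebedeva and Petrunin. The inequalities come from signed positive semidefinite stresses of rank at most two, and the embeddings are built from the stresses that are tight.
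\end{abstract}

\section{Introduction}

A geodesic metric space is $\CAT(0)$ if its geodesic triangles are at least as thin as the Euclidean triangles with the same side lengths. In the \emph{embedding problem} posed by Gromov~\cite[1.19$_+$]{g99}, \cite{g01}, we are given a metric space with $n$ points and have to decide, from its distances, whether it is isometric to a subset of some $\CAT(0)$ space.

We write $|ij|$ for the distance between points $i$ and $j$. Call a family of vectors $u_i\in\R^k$, one for each point, \emph{admissible} if $\sum_iu_i=0$ and the pairs $\{i,j\}$ of distinct points with $\langle u_i,u_j\rangle>0$ are pairwise disjoint. Each admissible family defines an inequality
\begin{equation}\label{eq:main}
\sum_{\{i,j\}}\langle u_i,u_j\rangle\,|ij|^2\le 0 .
\end{equation}
For $k=1$ these are the weighted quadruple inequalities of Gromov~\cite{g01} and Sturm~\cite{s03}. They solve the embedding problem for $n=4$ \cite{g01} and, by a theorem of Toyoda~\cite{t20}, for $n=5$. They are not sufficient for $n=6$. In this paper we show that six points require exactly one more dimension. We prove the following.
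\begin{itemize}
\item A six-point metric space embeds into a $\CAT(0)$ space if and only if it satisfies \eqref{eq:main} for all admissible families in $\R^2$ (Theorem~\ref{thm:main}).
\item Every six-point metric space that satisfies the octahedron comparison embeds into a $\CAT(0)$ space (Corollary~\ref{cor:oct}).
\item Every linear homogeneous inequality in the squared distances of six points that holds in all $\CAT(0)$ spaces is a sum of at most fifteen inequalities \eqref{eq:main} with $k=2$ (Corollary~\ref{cor:ineq}).
\end{itemize}

Several six-point conditions have been studied before. Alexander, Kapovitch and Petrunin~\cite{akp} introduced the $(4+2)$-point comparison. An example of Lebedeva, recorded in the arXiv version of \cite{akp}, shows that it is not sufficient even together with the quadruple inequalities. Toyoda~\cite{t24a} showed that her example satisfies all the inequalities of Andoni, Naor and Neiman~\cite{ann}, and he then found a further family of necessary inequalities on six points~\cite{t24b}. The necessity part of our theorem is elementary and is close in spirit to \cite{t24b}. The main content is the sufficiency.

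Lebedeva and Petrunin~\cite{lp21} proposed the \emph{octahedron comparison}: for every partition of six points into three pairs, the points can be mapped to a Hilbert space so that these three distances do not decrease and the other twelve do not increase. They asked whether it holds in $\CAT(0)$ spaces, and whether, conversely, it guarantees that a six-point space embeds; see also \cite{lp22,p25}. We answer the second question. Our characterization does not depend on the first, which we do not discuss.

The octahedron comparison is a signed matrix completion problem, and our approach has parallels in Tanigawa's study of the positive semidefinite completion problem~\cite{tan}. Following Connelly~\cite{c82}, he reads dual solutions as positive semidefinite stresses with prescribed signs. A tight stress on a few vertices, in his case a tight cycle, forces those vertices into a low-dimensional position. He then follows how such forced pieces interact, and assembles solutions by clique sums. With $\CAT(0)$ targets, collinear triples and planar convex quadruples take the place of tight cycles, and Reshetnyak gluing takes the place of the clique sum. From Lebedeva and Petrunin we borrow the use of convex hypersurfaces in Minkowski space~\cite{lp21}, and the plan of classifying extremal metrics, which they used for five points in nonnegative curvature~\cite{lp24}.

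The paper is organized as follows. In Section~\ref{sec:stress} we set up the cones of metrics, state the main theorem, and prove the necessity. In Section~\ref{sec:one} we give two ways of adding a sixth point to five points. In Section~\ref{sec:two} we show that a tight stress of rank two leads to an embedding, by means of Sch\"onhardt polyhedra. In Section~\ref{sec:cones} we construct embeddings into cones over $K_{3,3}$. In Section~\ref{sec:proof} we analyze the tight stresses of rank one and complete the proof.

\section{Forms, Stresses, and the Main Theorem}\label{sec:stress}

We use the following standard results without further reference; see \cite[Chapters I.7, II.1--II.5, II.11]{bh}. Rescalings, products and ultralimits of $\CAT(0)$ spaces are $\CAT(0)$. So is the union of two $\CAT(0)$ spaces glued along a complete convex subset (Reshetnyak gluing), and so is a complete, simply connected, locally $\CAT(0)$ length space. A two-dimensional Euclidean complex is locally $\CAT(0)$ if all cycles in its links have length at least $2\pi$. In a $\CAT(0)$ space, local geodesics are geodesics and geodesics are unique.

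\subsection{Three cones}

Let $V$ be a set of six points. We identify $V$ with the standard basis of $\R^V$, denote its convex hull by $\Delta$, and put $H=\{\lambda\in\R^V\mid\sum_i\lambda_i=0\}$. As in \cite{p18}, we encode the fifteen squared distances by the quadratic form
\[
Q(\lambda)=-\sum_{\{i,j\}}\lambda_i\lambda_j|ij|^2\qquad(\lambda\in H).
\]
Then $Q(i-j)=|ij|^2$, and the distances are Euclidean if and only if $Q$ is positive semidefinite. For $x,y\in\Delta$ with $Q(x-y)\ge0$ we write $|xy|=\sqrt{Q(x-y)}$. Adding $\delta$ times the form $E_{ij}(\lambda)=-\lambda_i\lambda_j$ increases $|ij|^2$ by $\delta$ and changes no other distance. Throughout, $P$ is a fixed positive definite form on $H$. Every form satisfies
\begin{equation}\label{eq:id}
(1-s)Q(z-x)+sQ(z-y)=s(1-s)Q(x-y)+Q\bigl(z-(1-s)x-sy\bigr).
\end{equation}

For disjoint $S,T\subset V$, a vector $\lambda\in H$ has \emph{type} $(S\,|\,T)$ if it is nonnegative on $S$, nonpositive on $T$, and zero elsewhere. It is \emph{simple} if it has at most two positive and at most two negative entries.

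A \emph{stress} is a symmetric $V\times V$ matrix with zero row sums. Stresses are dual to forms under the pairing given by $\langle\lambda\lambda^\top,Q\rangle=Q(\lambda)$. We regard a planar family $u_i=(\lambda_i,\mu_i)$ with sum zero as a pair $\lambda,\mu\in H$. Its Gram matrix $\lambda\lambda^\top+\mu\mu^\top$ is a positive semidefinite stress, and \eqref{eq:main} reads $Q(\lambda)+Q(\mu)\ge0$. Define
\begin{align*}
\cB&=\{Q\mid Q(\lambda)\ge0\text{ for all simple }\lambda\},\\
\cA&=\{Q\mid Q(\lambda)+Q(\mu)\ge0\text{ for all admissible }(\lambda,\mu)\},\\
\cC&=\{Q\mid Q\text{ is induced by a map from $V$ to a $\CAT(0)$ space}\}.
\end{align*}
All three are closed convex cones with $P$ in their interior. For $\cC$ this follows by taking products and ultralimits. Setting $\mu=0$ shows that $\cA\subseteq\cB$. Our main theorem is the following.

\begin{theorem}\label{thm:main}
$\cC=\cA$.
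\end{theorem}

A form $Q\in\cB$ is positive semidefinite on every triangle of $\Delta$, so it defines a pseudometric. By \eqref{eq:id}, any four distinct points satisfy
\begin{equation}\label{eq:F}
|vc|\le F_{ab}(v,c):=\min_{m\in[a,b]}\bigl(|vm|+|mc|\bigr).
\end{equation}
The right side is a continuous function of the other five distances among $v,c,a,b$.

The quadruple inequalities say that $\cC\subseteq\cB$. We need their converse for five points in the form obtained by Lebedeva and Petrunin.

\begin{theorem}[Toyoda~\cite{t20}; Lebedeva and Petrunin~\cite{lp21}]\label{thm:five}
Let $Q\in\cB$ and let $W\subset V$ have five points. Then $W$ admits a distance-preserving map to a $\CAT(0)$ space $Y$. One can take for $Y$ a subcomplex of the simplex on $W$ that contains all edges, where each simplex carries the Euclidean metric given by $Q$ and $Y$ carries the resulting length metric.
\end{theorem}

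The presence of all edges is stated at the end of the proof in \cite{lp21}.

\subsection{Necessity}

Fix points $z,z'$ of a $\CAT(0)$ space. For $\alpha,\beta\ge0$, not both zero, let $m$ be the point of the geodesic from $z$ to $z'$ at the fraction $\beta/(\alpha+\beta)$ of its length. For a point $p$ put
\[
D_p(\alpha,\beta)=\alpha|pz|^2+\beta|pz'|^2-\frac{\alpha\beta}{\alpha+\beta}|zz'|^2-(\alpha+\beta)\operatorname{dist}(p,m)^2,
\]
and $D_p(0,0)=0$. By the $\CAT(0)$ inequality, $D_p$ is nonnegative and concave. It is also positively homogeneous, and hence nondecreasing in both arguments. If $D_p$ vanishes at a point with $\alpha,\beta>0$, then it vanishes identically. By the flat triangle lemma~\cite[II.2.9]{bh}, this happens exactly when the triangle $pzz'$ is \emph{flat}, that is, its convex hull is isometric to a Euclidean triangle.

\begin{lemma}\label{lem:defect}
Let $Q$ be induced by points of a $\CAT(0)$ space and let $\lambda$ have type $(xx'\,|\,yzz')$. Then
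\[
Q(\lambda)\ge\sum_{p\in\{x,x',y\}}\lambda_pD_p(|\lambda_z|,|\lambda_{z'}|).
\]
In particular, $Q(\lambda)\ge0$ if the triangle $yzz'$ is flat.
\end{lemma}
\begin{proof}
Move the weights $\lambda_z$ and $\lambda_{z'}$ to the point $m$. The difference between the two sides is the value of the form of the four points $x,x',y,m$ on the resulting vector. This vector is simple.
\end{proof}

\begin{proposition}\label{prop:nec}
$\cC\subseteq\cA$.
\end{proposition}
\begin{proof}
Let $Q\in\cC$ and let $u$ be admissible. Choose a perfect matching $xx',yy',zz'$ of $V$ that contains all acute pairs. Consider the cone of positive semidefinite $2\times2$ matrices $A$ with $\langle Au_i,u_j\rangle\le0$ for all pairs outside the matching. The identity is a sum of extreme elements $A$ of this cone, so it suffices to treat the families $A^{1/2}u$. If $A$ has rank one, we get a quadruple inequality. If $A$ has rank two, then some nontrivial constraint is tight at $A$.

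We may therefore assume that $u_{x'}$ and $u_{y'}$ are positive multiples of $(1,0)$ and $(0,1)$. Then $\lambda$ is nonpositive on $y,z,z'$, and $\mu$ is nonpositive on $x,z,z'$. Moreover,
\begin{equation}\label{eq:signs}
\lambda_p\lambda_w+\mu_p\mu_w\le0\qquad(p\in\{x,y\},\ w\in\{z,z'\}).
\end{equation}
Suppose that $\lambda_x<0$. Then \eqref{eq:signs} gives $\lambda_w=0$, $\mu_x\mu_w=0$ and $\mu_y\mu_w\le0$ for $w=z,z'$. Hence $\lambda$ and $\mu$ are both simple and we are done. The case $\mu_y<0$ is symmetric.

Otherwise $\lambda$ has type $(xx'\,|\,yzz')$ and $\mu$ has type $(yy'\,|\,xzz')$. Add the two inequalities of Lemma~\ref{lem:defect}. The two terms with $D_x$ have a nonnegative sum, by \eqref{eq:signs}, homogeneity and monotonicity. The same holds for $D_y$. Thus
\begin{equation}\label{eq:slack}
Q(\lambda)+Q(\mu)\ge\lambda_{x'}D_{x'}(|\lambda_z|,|\lambda_{z'}|)+\mu_{y'}D_{y'}(|\mu_z|,|\mu_{z'}|),
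\end{equation}
and the right side is nonnegative.
\end{proof}

\subsection{Quadrangles}

Write $V=\{v,a,b,c,d,e\}$. Suppose that $\lambda$ has type $(de\,|\,abc)$ and $\mu$ has type $(vc\,|\,ab)$. Every $Q\in\cA$ satisfies
\begin{equation}\label{eq:star}
Q(\lambda)+Q(\mu)\ge0\qquad\text{if }\ \lambda_c\lambda_a\le|\mu_c\mu_a|\ \text{ and }\ \lambda_c\lambda_b\le|\mu_c\mu_b|,
\end{equation}
because only $vc$, $ab$ and $de$ can then be acute pairs.

A \emph{quadrangle} is a four-point subset of $V$ that is isometric to the vertex set of a strictly convex planar quadrilateral. We write $vc\times ab$ if $\{v,c,a,b\}$ is a quadrangle with diagonals $vc$ and $ab$. Its affine dependency $\mu$ has type $(vc\,|\,ab)$, has four nonzero entries, and satisfies $Q(\mu)=0$. Equality then holds in \eqref{eq:F}.

In a $\CAT(0)$ space, Lemma~\ref{lem:defect} applied to $\pm\mu$ shows that the four triangles of a quadrangle are flat. By the flat quadrilateral theorem~\cite[II.2.11]{bh}, the convex hull of a quadrangle is isometric to the solid planar quadrilateral.

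\begin{lemma}\label{lem:unpierced}
Let $Q\in\cA$, and suppose that $a,b,c$ lie in a quadrangle. Then $Q(\lambda)\ge0$ for every $\lambda$ of type $(xy\,|\,abc)$, where $x,y$ are any two other points.
\end{lemma}
\begin{proof}
We may assume that $vc\times ab$, with dependency $\mu$. If $v\notin\{x,y\}$, apply \eqref{eq:star} to $\epsilon\lambda$ and $\mu$ for small $\epsilon>0$. Otherwise only five points are involved, and we use Theorem~\ref{thm:five} and Lemma~\ref{lem:defect}.
\end{proof}

\section{Adding a Point to Five Points}\label{sec:one}

\subsection{Gluing a triangle}

Our first construction is a clique sum along an edge. To control the distances across the edge we need the following lemma on paths in the $2$-skeleton of $\Delta$. It is related to Toyoda's non-geodesic majorization theorem~\cite{t23}.

\begin{lemma}\label{lem:ladder}
Let $Q\in\cB$ and $m_0,m_n\in V$. Let $m_1,\dots,m_{n-1}$ be interior points of edges of $\Delta$ such that consecutive edges share exactly one vertex. Then $|m_0m_n|\le\sum_{i=1}^n|m_{i-1}m_i|$.
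\end{lemma}
\begin{proof}
For $0<i<n$ write $w_im_i=A_i+B_i$, where $w_i>0$ and $A_i,B_i$ are positive multiples of vertices. Choosing the $w_i$ one after another, we can arrange that $A_i=A_{i+1}$ or $B_i=B_{i+1}$ for $0<i<n-1$. We show that every sequence with this property satisfies
\[
\sum_{i=1}^n\frac{Q(m_i-m_{i-1})}{t_i-t_{i-1}}\ge\frac{Q(m_n-m_0)}{t_n-t_0}\qquad\text{for all }t_0<\dots<t_n.
\]
The lemma follows by letting $t_i-t_{i-1}$ tend to $|m_{i-1}m_i|$. We modify the sequence, without increasing the left side, until $n=1$.

Let $i$ be the first index at which $w_i$ is minimal. Write $t_i=(1-s)t_{i-1}+st_{i+1}$ and $\kappa=m_i-(1-s)m_{i-1}-sm_{i+1}$. By \eqref{eq:id}, the two terms containing $m_i$ add up to
\[
\frac1{t_{i+1}-t_{i-1}}\left(Q(m_{i+1}-m_{i-1})+\frac{Q(\kappa)}{s(1-s)}\right).
\]
Since $w_i$ is minimal, $\kappa$ is a nonnegative combination of $A_i$ and $B_i$ minus positive multiples of two vertices. So $\kappa$ is simple and $Q(\kappa)\ge0$. If $i\in\{1,n-1\}$, or if $m_{i-1},m_i,m_{i+1}$ have the same $A$ or the same $B$, we delete $m_i$ and $t_i$.

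Otherwise, up to symmetry, the three sums are $A+B'$, $A+B$ and $A'+B$. Put $w'=w_{i-1}+w_{i+1}-w_i$, which exceeds $w_i$. Replace $m_i$ by $(A'+B')/w'$, and move $t_i$ so that $s$ becomes $s'=(w_{i+1}-sw_i)/w'$. With $r=w_i/w'$, the vector $\kappa$ becomes $-r\kappa$, while $s'\ge r(1-s)$ and $1-s'\ge rs$. Hence the sum does not increase.

Each step decreases $n$, or keeps $n$ and increases $\sum_iw_i$. All $A_i$ and $B_i$ come from the original finite list, so the process terminates.
\end{proof}

\begin{lemma}\label{lem:ear}
Let $V=\{v,a,b,c,d,e\}$ and $Q\in\cA$. Among the forms in $\cA$ that agree with $Q$ on all pairs other than $vc,vd,ve$, there is a form $Q^+$ that maximizes these three distances simultaneously, and $Q^+\in\cC$.
\end{lemma}
\begin{proof}
Add $\epsilon P$ to all the forms in question. Since $\cC$ is closed and the three distances are bounded, we can pass to a limit afterwards. So we may assume that $Q$ is nondegenerate on every face of $\Delta$.

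Let $Y$ be the complex of Theorem~\ref{thm:five} for $V\setminus\{v\}$. A segment inside a simplex of $Y$ is a local geodesic, so the simplices are isometrically embedded. Glue the Euclidean triangle $vab$ to $Y$ along the edge $ab$. The result is $\CAT(0)$; let $Q^+$ be its form, which lies in $\cA$ by Proposition~\ref{prop:nec}. The construction does not use $|vc|,|vd|,|ve|$. By symmetry it suffices to prove, for an arbitrary form $Q\in\cA$ with the given twelve distances, that
\begin{equation}\label{eq:ear}
|vc|\le|vm|+\ell,\qquad\text{where }m\in[a,b]\text{ and }\ell=\operatorname{dist}_Y(m,c).
\end{equation}
This is clear if $m\in\{a,b\}$, so let $m$ be an interior point.

The geodesic from $m$ to $c$ is a polygonal path $m=m_0,m_1,\dots,m_k=c$ whose consecutive points lie in a common simplex of $Y$. Take $k$ minimal. Then nonconsecutive points do not lie in a common simplex. Let $\sigma_i$ be the support of $m_i$. For $0<i<k$ it follows that $\sigma_{i-1}\not\subseteq\sigma_i$ and $c\notin\sigma_i$.

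If $k=1$, then \eqref{eq:ear} follows from \eqref{eq:F}.

If $k\ge3$, then the tetrahedron $abde$ is not in $Y$, since it contains $m_0$ and $m_{k-1}$. Hence, for $0<i<k$, we have $|\sigma_{i-1}\cup\sigma_i|\le3$ and $|\sigma_i|\le2$. Apply Lemma~\ref{lem:ladder} to the path $v,m_0,m_1,\dots$, stopped at the first $m_i$ that is a vertex. The triangle inequality then gives \eqref{eq:ear}.

Let $k=2$ and put $z=m_1$. We may assume that $\sigma_1\subseteq\{a,d,e\}$. Put $s=|mz|/\ell$ and
\[
\lambda=\frac{z-(1-s)m-sc}{\sqrt{s(1-s)}}.
\]
By \eqref{eq:id}, $\ell^2=|mc|^2+Q(\lambda)$. If $\lambda_a>0$, then $-\lambda$ has type $(bc\,|\,\sigma_1)$, and $\sigma_1$ is a simplex of $Y$. So either $\lambda$ is simple or $\sigma_1$ is a flat triangle. In both cases $Q(\lambda)\ge0$, and \eqref{eq:ear} follows from \eqref{eq:F}.

If $\lambda_a\le0$, then $\lambda$ has type $(de\,|\,abc)$, and $\lambda_c\lambda_a$ and $\lambda_c\lambda_b$ are at most the coefficients of $a$ and $b$ in $m$. For $0<t<1$ we can thus apply \eqref{eq:star} to $\sqrt t\,\lambda$ and $(1-t)v+tc-m$. By \eqref{eq:id} this gives
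\[
(1-t)|vm|^2+t\ell^2\ge t(1-t)|vc|^2 .
\]
Taking $t=|vm|/(|vm|+\ell)$ proves \eqref{eq:ear}.
\end{proof}

We say that a third point $a$ is \emph{between} $v$ and $c$ if $|vc|=|va|+|ac|$. In that case the pair $vc$ is \emph{long}, and it is \emph{blocked by} $\{a\}$. If $vc\times ab$, then $vc$ is \emph{blocked by} $\{a,b\}$. Thus the \emph{blocked} pairs are the long pairs and the diagonals of quadrangles.

\begin{corollary}\label{cor:ear}
Let $Q\in\cA$ and let $v,c_1,c_2,c_3$ be distinct. Suppose that each $vc_i$ is blocked by a set containing no $c_j$ with $j>i$. Then $Q\in\cC$.
\end{corollary}
\begin{proof}
Take $Q^+$ from Lemma~\ref{lem:ear} for the pairs $vc_1,vc_2,vc_3$. Applying \eqref{eq:F} or the triangle inequality to $Q^+$ for $i=1,2,3$ in turn, we see that none of the three distances has increased. So $Q=Q^+$.
\end{proof}

\subsection{Five points in a plane}

The next lemma adapts the Minkowski space construction of \cite{lp21}.

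\begin{lemma}\label{lem:mink}
Let $f\in V$. Suppose that $Q(\lambda)\ge0$ whenever $\lambda_f=0$, and also whenever $\lambda_f>0$ and $\lambda$ has at most two positive entries. Then $Q\in\cC$.
\end{lemma}
\begin{proof}
After adding $\epsilon P$, we may assume that these inequalities are strict for $\lambda\ne0$ and that $Q$ is nondegenerate. If $Q$ is positive definite we are done. Otherwise we identify the affine hull of $\Delta$ with $\R^4\times\R$ so that $Q=\|x\|^2-\tau^2$, the points of $V\setminus\{f\}$ have $\tau=0$, and $f$ has $\tau>0$. Every nonzero vector of the cone $T=\{\tau\ge\|x\|\}$ then has at least three positive entries.

For a pair $ab$, the cone $\{\lambda\in H\mid\lambda_i\le0\text{ for }i\ne a,b\}$ meets $T$ only in $0$. By separation there is an affine function that vanishes at $a$ and $b$, is nonnegative on $V$, and has linear part positive on $T\setminus\{0\}$. After a perturbation it is positive at the other four vertices. After scaling it equals $\tau-h_{ab}(x)$ with $\|\nabla h_{ab}\|<1$. Put $h=\max_{ab}h_{ab}$. The edge $ab$ lies on the graph of $h$, and $h=h_{ab}$ near the projection of its interior.

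Let $h_\delta$ be the convolution of $h$ with an even mollifier of radius $\delta$. The graph of $h_\delta$ is a smooth, convex, uniformly spacelike hypersurface. It is complete and has nonpositive sectional curvature by the Gauss equation, so it is $\CAT(0)$. For small $\delta$, any given compact segment in the interior of an edge lies in an affine piece of this graph, and so it is a geodesic. Hence the distances between the points of the graph above the projections of $V$ tend to those of $Q$ as $\delta\to0$.
\end{proof}

\begin{lemma}\label{lem:planar}
Let $Q\in\cA$. Suppose that $W=V\setminus\{f\}$ is isometric to a five-point planar set whose convex hull has at least four vertices. Then $Q\in\cC$.
\end{lemma}
\begin{proof}
Suppose that the hypothesis of Lemma~\ref{lem:mink} fails. Take $\lambda$ of minimal support with $\lambda_f>0$, at most two positive entries, and $Q(\lambda)<0$.

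Let $\rho$ be an affine dependency of $W$ supported in the support of $\lambda$. Since $Q(\rho)=0$, the function $s\mapsto Q(\lambda+s\rho)$ is affine. By minimality, the interval of those $s$ for which $\lambda+s\rho$ has the same signs as $\lambda$ is unbounded. Hence the points where $\lambda$ is negative are affinely independent. As $\lambda$ is not simple, they form a triangle $abc$.

By Lemma~\ref{lem:unpierced}, this triangle lies in no quadrangle. So the hull of $W$ has exactly four vertices, and the fifth point is one of $a,b,c$. Each of the other two points $x\in W$ is a hull vertex and lies outside the triangle. The dependency on $\{x,a,b,c\}$ that is positive at $x$ is therefore also positive at one of $a,b,c$. By the previous paragraph, $\lambda_x=0$. Thus $\lambda$ has type $(f\,|\,abc)$.

For a point $z$ of the plane, let $\nu(z)$ be its vector of barycentric coordinates with respect to $abc$. Then $Q(f-\nu(z))=\|z-z_0\|^2+\eta$ for some $z_0$ and $\eta$. This function is nonnegative on the boundary of the triangle and negative somewhere inside. So $\eta<0$ and $z_0$ is inside the triangle.

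We claim that $|fx|<\|x-z_0\|$ for all $x\in W$. This is clear for $a,b,c$. For another $x$, let $z$ be the point where $[z_0,x]$ leaves the triangle. By \eqref{eq:F},
$|fx|\le\sqrt{\|z-z_0\|^2+\eta}+\|x-z\|<\|x-z_0\|$.

Finally, write $z_0$ as the barycenter of a probability vector $\nu$ supported on three hull vertices. Then $Q(f-\nu)=\sum_x\nu_x(|fx|^2-\|x-z_0\|^2)<0$. This contradicts Lemma~\ref{lem:unpierced}.
\end{proof}

\section{Tight Stresses of Rank Two}\label{sec:two}

In this section we show that the part of the boundary of $\cA$ lying in the interior of $\cB$ is contained in $\cC$. The models are the nonconvex polyhedra of Sch\"onhardt~\cite{sch}, with their length metrics. For a general discussion of $\CAT(0)$ subsets of $\R^3$, see \cite{akp19}.

Write $V=\{a_i,b_i\mid i\in\mathbb Z/3\}$ and call the pairs $a_ib_i$ \emph{clusters}. For a pair $e$ meeting two clusters, let $F_e$ be the bound \eqref{eq:F} for $e$ with respect to the third cluster. Given $p:V\to\R^3$ and a set $I$ of such pairs, let $Q_I$ be obtained from the Euclidean form of $p$ by replacing the length of each $e\in I$ by $F_e$, computed from $p$.

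\begin{lemma}\label{lem:schon}
Let $u=(\lambda,\mu)$ be nonzero planar vectors with sum zero whose directions occur in the weak cyclic order $a_1,b_1,a_2,b_2,a_3,b_3$. Suppose that the vectors of any two clusters lie in an open half-plane. Let $p:V\to\R^3$ have $\operatorname{span}\{\lambda,\mu\}$ as its space of affine dependencies. Put $e_i=b_{i+1}a_{i+2}$. Then $Q_I\in\cC$ for every $I\subseteq\{e_1,e_2,e_3\}$.
\end{lemma}
\begin{proof}
By continuity we may assume that no two of the vectors are parallel. We identify $V$ with its image under $p$. The family $u$ is a Gale diagram of $p$ (see \cite[Lecture 6]{z}), and three of its vectors span the plane positively exactly when they belong to different clusters. Hence $O=\operatorname{conv}V$ is an octahedron with diagonals $a_ib_i$.

Let $T_i$ be the tetrahedron spanned by $a_i,b_i$ and $e_i$. Its two faces through $e_i$ are facets of $O$. We call the other two its \emph{inner faces}. Let $U_i$ be $T_i$ with the inner faces removed; this set is open in $O$.

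A point of $T_1\cap T_2$ gives an affine dependency that is nonnegative at $b_1,a_3$ and nonpositive at $a_2,b_3$. Every dependency has the form $j\mapsto\langle\xi,u_j\rangle$, and these signs alternate in the cyclic order, so $\xi=0$. Thus $T_1\cap T_2$ is the common edge $a_1b_2$, and similarly for the other pairs of tetrahedra.

Put $X=O\setminus\bigcup_{e_i\in I}U_i$. Collapsing each removed tetrahedron onto its inner faces shows that $X$ is simply connected. It contains the segments between all pairs of vertices not in $I$.

Away from the vertices, $X$ is locally Euclidean or is the product of a line and a planar sector, so it is locally $\CAT(0)$ there. The link of a vertex in $O$ is a convex spherical quadrilateral in an open hemisphere. The vertex lies in two of the tetrahedra. One of them cuts a triangular notch along a side of the quadrilateral, and the other cuts off a corner. These two triangles meet only in a vertex. So the link in $X$ is a simple polygon in an open hemisphere. Such a polygon can be triangulated by diagonals, and the cone over it is $\CAT(0)$ by Reshetnyak gluing. Hence $X$ is $\CAT(0)$ in its length metric.

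It remains to find the distance between the ends of $e_i\in I$. The shortest path between them in the two inner faces of $T_i$ has length $F_{e_i}$ and passes through a point $m\in[a_i,b_i]$. We check that it is a local geodesic of $X$ at $m$. If $m$ is an interior point, this holds because the dihedral angle of $X$ along $a_ib_i$ exceeds $\pi$. If $m$ is a vertex, the two sides of the notch in its link have total length at least $\pi$. They form a locally shortest path in the link. Locally shortest paths with given ends are unique in a simple planar polygon, and by central projection also in the link. So the two directions at $m$ are at distance at least $\pi$, as required.
\end{proof}

\begin{lemma}\label{lem:boundary}
Let $Q$ lie on the boundary of $\cA$, and suppose that $Q$ is positive on all nonzero simple vectors. Then $Q\in\cC$.
\end{lemma}
\begin{proof}
By compactness there is a nonzero admissible $u=(\lambda,\mu)$ with $Q(\lambda)+Q(\mu)=0$.

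\medskip\noindent\emph{Step 1: the shape of $u$.}
There is no orthonormal basis of the plane in which $\lambda$ and $\mu$ are both simple. Also, no $u_i$ is zero. Indeed, $Q-\epsilon P\in\cB$ for small $\epsilon$. If $u$ were supported on five points, Theorem~\ref{thm:five} and Proposition~\ref{prop:nec} would make its inequality valid for $Q-\epsilon P$, and hence strict for $Q$.

The graph of acute pairs has at least three components. At most four nonzero planar vectors are pairwise nonacute, and four such vectors form a rectangular cross. So four components would put all $u_i$ on two orthogonal lines and make $\lambda,\mu$ simple. Hence there are exactly three acute pairs, which we take as the clusters. They span three disjoint arcs of directions, each of length less than $\pi/2$, separated by three \emph{gaps} of length at least $\pi/2$. Call a cluster \emph{degenerate} if its arc is a point, and a gap \emph{right} if its length is $\pi/2$.

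A degenerate cluster does not lie between two right gaps, and a right gap does not lie between two degenerate clusters. In either situation, taking the first axis along a degenerate cluster would make $\lambda$ and $\mu$ simple. It follows that any two clusters lie in an open half-plane.

It also determines the set $J$ of pairs with $\langle u_i,u_j\rangle=0$. Each right gap contributes either one pair or a \emph{fork}, which consists of the two pairs joining one point to a degenerate cluster. The contributions of different gaps are vertex-disjoint. We have $|J|\le3$, except in one case: the clusters are $vc$, $ab$, $de$, only the last two are degenerate, and $J=\{vd,ve,ca,cb\}$.

\medskip\noindent\emph{Step 2: equilibrium.}
Near $u$, a family with sum zero is admissible if it satisfies $E_e(\lambda)+E_e(\mu)\ge0$ for all $e\in J$. These constraints have independent gradients, because $J$ is a forest and the directions of the $u_i$ can be varied freely while the lengths are adjusted to keep the sum zero. Since $u$ minimizes $Q(\lambda)+Q(\mu)$, there are Lagrange multipliers $\delta_e\ge0$ such that $\lambda$ and $\mu$ lie in the kernel of
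\[
Q'=Q-\sum_{e\in J}\delta_eE_e .
\]
Let $p$ map $V$ to the quotient of the affine hull of $\Delta$ by $\operatorname{span}\{\lambda,\mu\}$. Then $Q'$ is a form on this three-dimensional space.

\medskip\noindent\emph{Step 3: $Q'$ is positive semidefinite.}
Suppose first that $|J|\le3$, and let $\kappa\in H$. Consider velocities $\dot u_i=Au_i+\kappa_i\xi$ with $A$ symmetric and $\xi\in\R^2$. The functionals $A\mapsto\langle Au_i,u_j\rangle$, $ij\in J$, have rank at least $|J|-1$. This is clear for $|J|\le2$. For $|J|=3$ there are two right gaps, and the arc between them has length strictly between $0$ and $\pi/2$, so they give independent functionals.

Hence some velocity with $\xi\ne0$ preserves all orthogonality relations of $J$ to first order. It is tangent to a curve $u(t)$ of admissible families that preserves them exactly. Along this curve,
\[
0\le Q(\lambda(t))+Q(\mu(t))=Q'(\lambda(t))+Q'(\mu(t))=t^2\|\xi\|^2Q'(\kappa)+o(t^2).
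\]
So $Q'(\kappa)\ge0$.

Now let $J=\{vd,ve,ca,cb\}$, and take $Q^+\in\cC$ from Lemma~\ref{lem:ear}. Increasing $|vc|,|vd|,|ve|$ does not increase $Q(\lambda)+Q(\mu)$, so $Q^+(\lambda)+Q^+(\mu)=0$. Apply \eqref{eq:slack} to a model of $Q^+$, with each pair of $J$ in the role of $x'y'$. The entries $\lambda_z,\lambda_{z'},\mu_z,\mu_{z'}$ there are nonzero, so the triangles $abd$, $abe$, $ade$, $bde$ are flat. By Lemma~\ref{lem:defect}, $Q^+$ is positive semidefinite on the face $abde$, where it agrees with $Q$ and $Q'$. The images of $a,b,d,e$ under $p$ are affinely independent, because $u_v$ and $u_c$ are linearly independent. So $Q'$ is positive semidefinite.

\medskip\noindent\emph{Step 4: a box of metrics.}
Add to $Q$ and $Q'$ a small positive definite form of the three-dimensional space. We may thus assume that $Q'$ is the Euclidean form of $p:V\to\R^3$. For $e\in J$, none of the five pairs on which $F_e$ depends lies in $J$. So the $Q$-length of $e$ lies between its Euclidean length and $F_e$. Therefore $Q$ is a convex combination of the forms $Q_I$ with $I\subseteq J$.

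We show that $Q_I\in\cC$ by induction on $|I|$. If $I$ contains no complete fork, we can label the points of the degenerate clusters so that Lemma~\ref{lem:schon} applies. Suppose that $I$ contains a fork $vd,ve$, and let $c$ be the other point of the cluster of $v$. The forms $Q_{I\setminus\{vd\}}$ and $Q_{I\setminus\{ve\}}$ lie in $\cC$, and Lemma~\ref{lem:ear} gives a form $Q^+\in\cC$ dominating both. By \eqref{eq:F}, the pairs $vd$ and $ve$ have lengths exactly $F_{vd}$ and $F_{ve}$ in $Q^+$. The inequality of $u$ prevents $|vc|$ from increasing. Hence $Q^+=Q_I$.
\end{proof}

\begin{corollary}\label{cor:local}
If $Q\in\cA\setminus\cC$, then $\cA$ and $\cB$ coincide in a neighborhood of $Q$.
\end{corollary}
\begin{proof}
Otherwise there are $Q_n\in\cB\setminus\cA$ tending to $Q$. Let $t_n>0$ be minimal with $Q_n+t_nP\in\cA$. Then $t_n\to0$, and $Q_n+t_nP\in\cC$ by Lemma~\ref{lem:boundary}. So $Q\in\cC$, a contradiction.
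\end{proof}

\section{Cones over $K_{3,3}$}\label{sec:cones}

Let $V$ be the vertex set of $K_{3,3}$ with parts $\{a,b,f\}$ and $\{c,d,e\}$. Suppose that we are given radii $r_i>0$ for the vertices and angles $\theta_{ij}>0$ for the edges. For each edge $ij$ take an infinite flat sector of angle $\theta_{ij}$ with apex $o$. Mark $i$ and $j$ on its two boundary rays at distances $r_i$ and $r_j$ from $o$. Let $Z$ be obtained by gluing the nine sectors along the segments $[o,i]$ only.

If a $4$-cycle has total angle $2\pi$, its four sectors form a \emph{slit plane}. This is a Euclidean plane cut along the four rays that start at the marked points and point away from $o$.

\begin{lemma}\label{lem:cone}
Suppose that every $4$-cycle has total angle at least $2\pi$ and that $\theta_{ac},\theta_{ad},\theta_{ae}\le\pi$. Then $Z$ is $\CAT(0)$, and every slit plane, with its length metric, is isometrically embedded in $Z$.
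\end{lemma}
\begin{proof}
A $6$-cycle is split into two $4$-cycles by its chord at $a$, so its total angle is at least $4\pi-2\pi$. Thus the link of $o$ has no cycle shorter than $2\pi$. Near every other point, $Z$ is Euclidean or consists of half-planes glued along a line or a ray. Since $Z$ contracts radially, it is $\CAT(0)$.

A cycle of length $2\pi$ is isometrically embedded in the link of $o$. The link of a marked point is a tripod, and a slit plane uses two of its legs. So shortest paths in a slit plane are local geodesics of $Z$.
\end{proof}

We use two consequences. If the marked points of a slit plane form a strictly convex quadrilateral, and $o$ is strictly on the inner side of three of its sides, then the slits do not enter the quadrilateral and its six distances are Euclidean in $Z$. If the segment $[x,y]$ and the slits at $x$ and $y$ separate the other two marked points $b$ and $f$, then the distance from $b$ to $f$ in $Z$ is at least $F_{xy}(b,f)$, computed in the plane.

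\begin{lemma}\label{lem:path}
Let $Q\in\cB$ satisfy $ab\times ce$, $ab\times cd$, $af\times cd$ and $af\times de$. If $bf$ is blocked, then $Q\in\cC$.
\end{lemma}
\begin{proof}
The four quadrangles contain all pairs except $bf$. It suffices to find a form in $\cC$ with the same fourteen distances in which $bf$ has length at least $\min F_{xy}(b,f)$, the minimum being over the pairs $xy\subset\{c,d,e\}$. Indeed, that length is at least $|bf|$ by \eqref{eq:F}, and at most $|bf|$ because $bf$ is blocked.

Let $\gamma_{xy}$ be the angle at $a$ of the Euclidean triangle $axy$. If this triangle lies in a quadrangle, then $\gamma_{xy}\le\gamma_{xw}+\gamma_{wy}$ for every further point $w$. To see this, embed the quadrangle and $w$ by Theorem~\ref{thm:five}. Then $\gamma_{xy}$ is the Alexandrov angle, and the other two Alexandrov angles are at most $\gamma_{xw}$ and $\gamma_{wy}$.

Define $\phi_c,\phi_d,\phi_e$ by $\phi_x+\phi_y=\gamma_{xy}$, and put $\phi_b=\phi_c-\gamma_{bc}$ and $\phi_f=\phi_d-\gamma_{fd}$. Then
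\[
2\phi_b=\gamma_{db}+\gamma_{be}-\gamma_{de},\qquad
2\phi_f=\gamma_{cf}+\gamma_{fe}-\gamma_{ce},\qquad
2\phi_e=\gamma_{ce}+\gamma_{ed}-\gamma_{cd}
\]
are nonnegative. Glue three half-planes along a line, and take a ray $R$ in this line starting at $a$. Place $b,c$ in the first half-plane, $f,d$ in the second, and $e$ in the third, each point $x$ at distance $|ax|$ from $a$ and at angle $\phi_x$ from $R$. This realizes the fourteen distances, and each quadrangle lies in the plane formed by two of the half-planes. The construction below uses only this configuration. Since $\cC$ is closed, we may perturb it and assume that all $\phi_x$ are positive.

Let $o\in R$ be at distance $s>0$ from $a$. Let $r_x$ be the distance from $o$ to $x$. For $x\ne a$ let $\psi_x\in(0,\pi)$ be the angle $aox$; it decreases with $s$. For $x,y$ in different half-planes, let $s_{xy}$ be the value of $s$ for which $o\in[x,y]$, that is, $\psi_x+\psi_y=\pi$. Put
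\[
s^*=\min\bigl\{\max(s_{bd},s_{be}),\ \max(s_{fc},s_{fe})\bigr\}.
\]
For $s\le s^*$, the point $o$ lies in one of the two quadrilaterals with side $bc$, so it is strictly on the same side of the line $bc$ as $a$. In particular $\psi_b>\psi_c$. The same holds for the line $fd$, and $\psi_f>\psi_d$. Define $\theta_{ax}=\psi_x$ for $x=c,d,e$, and
\[
\theta_{bc}=\psi_b-\psi_c,\qquad\theta_{fd}=\psi_f-\psi_d,\qquad
\theta_{xy}=2\pi-\psi_x-\psi_y\quad(xy=bd,be,fc,fe).
\]
The four cycles given by the quadrangles have total angle $2\pi$. Their slit planes reproduce the four quadrilaterals, with $o$ strictly inside the two sides at $a$ and the side $bc$ or $fd$. The cycles $adbe$ and $acfe$ have total angles $4\pi-2\psi_b$ and $4\pi-2\psi_f$. The cycles $bcfd$, $bcfe$ and $bdfe$ have total angle at least $2\pi$ if and only if, respectively,
\begin{equation}\label{eq:girth}
\psi_c+\psi_d\le\pi,\qquad\psi_c+\psi_e+\psi_f\le2\pi,\qquad\psi_d+\psi_e+\psi_b\le2\pi .
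\end{equation}

These inequalities hold at $s^*$. By symmetry we may assume that $s^*=\max(s_{bd},s_{be})$. The ray $R$ meets the diagonals $cd$ and $ce$ before the sides $bd$ and $be$, respectively. So $s^*$ is at least $s_{cd}$, $s_{ce}$ and $s_{bd}$, and these three bounds give the three inequalities. For small $s$ the first inequality fails. Choose the least $s$ for which \eqref{eq:girth} holds. By Lemma~\ref{lem:cone}, the space $Z$ is $\CAT(0)$ and has the fourteen prescribed distances.

One of the inequalities \eqref{eq:girth} is now an equality and gives a further slit plane. If it is the first, then $o\in[c,d]$, and $[c,d]$ with its two slits separates $b$ from $f$. If it is the second, then $\theta_{cb}+\theta_{be}=\psi_f<\pi$. These two sectors also belong to the slit plane of $ab\times ce$, where the slit at $b$ misses $[c,e]$. So $b$ lies beyond $[c,e]$ as seen from $o$, and $[c,e]$ with its two slits separates $b$ from $f$. The third case is symmetric. In each case the five distances entering $F_{xy}(b,f)$ have their prescribed values in the plane, and we obtain the required bound.
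\end{proof}

\begin{lemma}\label{lem:grid}
Let $Q\in\cB$ satisfy $ab\times cd$, $ab\times ce$, $af\times cd$ and $af\times ce$. Suppose that $c$ is between $b$ and $f$, and that one of $a,b,f$ is between $d$ and $e$. Then $Q\in\cC$.
\end{lemma}
\begin{proof}
The four quadrangles have the common side $ac$. Draw them in one plane, on the same side of $ac$. This realizes all distances except $|bf|$ and $|de|$. After exchanging $b$ with $f$, or $d$ with $e$, we may assume that $\angle cab\le\angle caf$ and $\angle acd\le\angle ace$.

Let $o$ be the intersection of $[a,f]$ and $[c,e]$, and let $r_x$ be the distance from $o$ to $x$. As seen from $o$, the points $a,c,b,f,e,d$ have polar angles
\[
0<\alpha<\beta\le\pi<\pi+\alpha\le\delta<2\pi,
\]
where $a$, $f$ and $e$ correspond to $0$, $\pi$ and $\pi+\alpha$. Put $\theta_{ad}=2\pi-\delta$ and $\theta_{ae}=\pi-\alpha$. For the other seven edges let $\theta$ be the absolute difference of the polar angles.

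The four cycles given by the quadrangles have total angle $2\pi$, and so do $adfe$ and $bcfe$. The cycles $adbe$ and $bcfd$ have total angles $4\pi-2\beta$ and $2\delta-2\alpha$, both at least $2\pi$. The cycle $bdfe$ has total angle $4\pi-2\theta_{bc}-2\theta_{ad}$. Since $c$ is between $b$ and $f$, the minimum defining $F_{ce}(b,f)$ is attained at $c$, and so $\angle bco+\angle fco\ge\pi$. The angle sums of the triangles $bco$ and $fco$ now give $\theta_{bc}+\theta_{ad}\le\theta_{bc}+\theta_{fc}<\pi$. Hence Lemma~\ref{lem:cone} applies.

In each of the four quadrilaterals, $o$ is strictly inside the three sides that contain $a$ or $c$. So $Z$ has the thirteen prescribed distances. The slit planes $bcfe$ and $adfe$ show that the other two distances in $Z$ are at least $F_{ce}(b,f)\ge|bf|$ and $F_{af}(d,e)\ge|de|$. The triangle inequality gives the reverse bounds.
\end{proof}

\section{Tight Stresses of Rank One}\label{sec:proof}

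In this section we assume that $\cA\ne\cC$ and derive a contradiction.

\subsection{A rigid counterexample}

Let $Q\in\cB$ have positive distances. We call $Q$ \emph{rigid} if its multiples are the only forms $S$ with the following two properties.
\begin{description}
\item[(r1)] On each quadrangle, the affine dependency lies in the kernel of the restriction of $S$.
\item[(r2)] On each collinear triple, $S$ is proportional to $Q$.
\end{description}
The next lemma chooses a generic separating stress, so that these linear conditions already determine the counterexample. A similar use of genericity appears in the work of Gortler and Thurston~\cite{gt}.

\begin{lemma}\label{lem:rigid}
There is a rigid $Q\in\cA\setminus\cC$.
\end{lemma}
\begin{proof}
Let $\Omega_0$ be the stress with $\langle\Omega_0,Q\rangle=\sum|ij|^2$. The hyperplane $\langle\Omega_0,Q\rangle=1$ meets each of our cones in a compact base. By separation, there is a nonempty open set of stresses $\Omega$ that are positive on the base of $\cC$ and negative somewhere on $\cA$. By Sard's theorem we can choose such an $\Omega$ that is a regular value of each of the finitely many maps
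\[
(\lambda^1,\dots,\lambda^N,\tau)\mapsto\sum_{k=1}^N\lambda^k(\lambda^k)^\top-\tau\Omega_0,
\]
where $N\le15$ and $\lambda^k$ ranges over the vectors of $H$ supported in a fixed set $V_k\subseteq V$.

Let $Q$ minimize $\Omega$ on the base of $\cA$, with value $-\tau<0$. Then $Q\notin\cC$, so its distances are positive by Theorem~\ref{thm:five}. By Corollary~\ref{cor:local} and convexity, $Q$ also minimizes $\Omega$ on the base of $\cB$. The matrices $\lambda\lambda^\top$ with $\lambda$ simple generate a closed cone, which is therefore the dual of $\cB$. Hence $\Omega+\tau\Omega_0=\sum_{k=1}^N\lambda^k(\lambda^k)^\top$, where $N\le15$ and the $\lambda^k$ are nonzero simple vectors with $Q(\lambda^k)=0$.

Let $V_k$ be the support of $\lambda^k$. Nearby vectors with this support are simple, so $\lambda^k$ lies in the kernel of the restriction of $Q$ to $V_k$. Thus $V_k$ is a collinear triple, a collinear quadruple, or a quadrangle. A form $S$ satisfying (r1) and (r2) therefore also has $\lambda^k$ in the kernel of its restriction to $V_k$. So $S$ annihilates the derivative of the above map in all directions except that of $\tau$. Since the derivative is surjective, these forms $S$ span at most a line.
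\end{proof}

We fix such a $Q$ for the rest of the proof. Let $q$ be the number of its quadrangles and $l$ the number of its long pairs. The linear system (r1), (r2) has rank $14$.

\begin{lemma}\label{lem:count}
The following hold.
\begin{description}
\item[(i)] Every pair lies in a quadrangle or in a collinear triple.
\item[(ii)] A quadrangle contributes at most $3$ to the rank, and (r2) contributes at most $2l$. In particular, $3q+2l\ge14$.
\item[(iii)] Four quadrangles $\{a,b,x,y\}$, with $x\in\{c,d\}$ and $y\in\{e,f\}$, contribute at most $10$ if $ab$ is a side of all of them or a diagonal of all of them.
\item[(iv)] Three quadrangles $ab\times cd$, $ab\times ce$, $ab\times de$ contribute at most $8$.
\end{description}
\end{lemma}
\begin{proof}
(i) Otherwise some $E_{ij}$ would solve the system.

(ii) The first claim is clear. By uniqueness of geodesics, a long pair together with all points between its ends is isometric to a set $x_0<\dots<x_k$ of reals. Impose (r2) on one triple $x_0,x_i,x_k$ for each long pair; this gives $2l$ equations. By induction on $k$, they force $S$ to be proportional to $Q$ on each of these sets.

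(iii) The four quadrangles can be drawn together in one plane. The quadratic forms of this plane, together with $E_{cd}$ and $E_{ef}$, give a five-dimensional space of solutions.

(iv) Only ten distances occur. Two independent solutions on these five points are $Q$ and the form of the orthogonal projection to the line $ab$.
\end{proof}

\subsection{Quadrangles sharing a triangle}

If two quadrangles share three points, each has one diagonal in the common triangle. If these diagonals coincide, the quadrangles have the form $ab\times cd$, $ab\times ce$, and we call them a \emph{book}. Otherwise they have the form $vc\times ad$, $vd\times cb$, and we call them a \emph{fan} with \emph{inner points} $c,d$.

\begin{lemma}\label{lem:rules}
With the notation above, and with $f$ denoting the sixth point, the following hold.
\begin{description}
\item[(i)] No long pair lies in a quadrangle.
\item[(ii)] For a book, the triangle $cde$ lies in no quadrangle, and $cf$ is not blocked.
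\item[(iii)] For a fan, neither $abc$ nor $abd$ lies in a quadrangle, and neither $cf$ nor $df$ is blocked.
\item[(iv)] Three quadrangles within five points have the form $ab\times cd$, $ab\times ce$, $ab\times de$.
\end{description}
\end{lemma}
\begin{proof}
(i) Embed the quadrangle and a point between two of its vertices by Theorem~\ref{thm:five}. The fifth point lies in the convex hull of the quadrangle, and Lemma~\ref{lem:planar} gives $Q\in\cC$.

The claims on blocked pairs follow from Corollary~\ref{cor:ear}. For a book use the pairs $cd,ce,cf$. For a fan use $cv,cb,cf$, or $dv,da,df$.

For the claims on triangles, draw the two quadrangles in one plane so that they share the common triangle. Let $i,j$ be the two unshared points. On these five points, $Q$ is the planar form plus $\delta E_{ij}$ for some $\delta$. Hence
\[
Q(\kappa)=-\delta\kappa_i\kappa_j
\]
for every linear combination $\kappa$ of the two dependencies $\lambda,\lambda'$.

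We have $\delta\ne0$. Otherwise the five points are planar, and by Lemma~\ref{lem:planar} their hull is a triangle. A quadrangle then consists of the two remaining points and two hull vertices lying strictly on one side of the line through them. At most one pair of hull vertices has this property, a contradiction.

(ii) Let $\lambda$ and $\lambda'$ have types $(cd\,|\,ab)$ and $(ce\,|\,ab)$. For $s>0$ the vector $s\lambda-\lambda'$ is positive at $d$ and negative at $e$. As $s$ grows, its entry at $c$ turns positive and those at $a$ and $b$ turn negative. It is simple at the first or at the last moment when one of the entries at $a,b$ vanishes. Hence $\delta>0$. Then $Q(\lambda+\lambda')<0$, and Lemma~\ref{lem:unpierced} applies.

(iii) Let $\lambda$ and $\lambda'$ have types $(vc\,|\,ad)$ and $(vd\,|\,cb)$. The combination $\lambda-s\lambda'$ vanishing at $v$ has type $(bc\,|\,ad)$, so $\delta>0$. Then $Q(\lambda+s\lambda')<0$ for all $s>0$. Choose $s$ so that the entry at $c$ vanishes. The vector is not simple, so it has type $(v\,|\,abd)$, and Lemma~\ref{lem:unpierced} applies to $abd$. The triangle $abc$ is symmetric.

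(iv) Any two of the quadrangles share a triangle, and the third contains their two unshared points. By (iii), no two of them form a fan. If two of them are $ab\times cd$ and $ab\times ce$, the third is $\{a,b,d,e\}$ by (ii). It forms a book with the first, so $ab\times de$.
\end{proof}

A long pair $vc$ is always blocked by some $\{a\}$ such that $va$ is not long: take the point between $v$ and $c$ that is nearest to $v$. We use such blocking sets below. In particular, by Corollary~\ref{cor:ear}, no point lies in three long pairs.

\begin{lemma}\label{lem:nofan}
There is no fan.
\end{lemma}
\begin{proof}
Suppose that $vc\times ad$ and $vd\times cb$. We use Lemma~\ref{lem:rules} throughout. The pairs $fc$ and $fd$ are not blocked, and all long pairs are among $ab,fv,fa,fb$.

Every further quadrangle contains $f$, and the only possible quadrangle containing $a$ and $b$ is $K_0=\{f,v,a,b\}$. The set $\{f,a,c,d\}$ is not a quadrangle. Its diagonals would be $fa$ and $cd$, so with $vc\times ad$ it would form a fan with inner point $c$, although $cb$ is blocked. The same holds for $\{f,b,c,d\}$. So every further quadrangle contains both $f$ and $v$. Moreover, each of $V\setminus\{b\}$ and $V\setminus\{a\}$ contains at most one of them, since otherwise $fc$ or $fd$ would be a diagonal by (iv).

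As $f$ lies in at most two long pairs, we have $l\le3$ and hence $q\ge3$. So $fv$ lies in a quadrangle and is not long. The pairs $ab$ and $af$ are not both long, by Corollary~\ref{cor:ear} for $ad,ab,af$. So $l\le2$ and $q\ge4$. If $K_0$ is a quadrangle, then $l=0$ and $q\ge5$.

In either case there are exactly two further quadrangles other than $K_0$, one $K\subset V\setminus\{b\}$ and one $K'\subset V\setminus\{a\}$. Neither is $\{f,v,c,d\}$, which lies in both sets. So $a\in K$ and $b\in K'$, and only $ab$ can be long. By Lemma~\ref{lem:count}(ii), either $ab$ is long or $K_0$ is a quadrangle. By Lemma~\ref{lem:count}(i), one of $K,K'$ contains $c$ and the other contains $d$.

\medskip\noindent
Case 1: $K=\{f,v,a,d\}$ and $K'=\{f,v,b,c\}$. Either $fv\times ad$, and $K$ forms a book with $vc\times ad$; or $fa\times vd$, and they form a fan with inner points $v,a$. In both cases the triangle $fvc$ lies in no quadrangle. But it lies in $K'$.

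\medskip\noindent
Case 2: $K=\{f,v,a,c\}$ and $K'=\{f,v,b,d\}$. If $fv\times ac$, then $K$ and $vc\times ad$ form a fan with inner points $v,a$, which is impossible because $fvd$ lies in $K'$. So $fa\times vc$, and symmetrically $fb\times vd$. The book $vc\times ad$, $vc\times af$ shows that $ab$ is not blocked. Hence $K_0$ is a quadrangle, and by symmetry we may assume that $bv\times af$. Together with $bf\times vd$ this is a fan with inner points $v,f$. Its sixth point is $c$, but $vc$ is blocked, a contradiction.
\end{proof}

\begin{lemma}\label{lem:degree}
Every point lies in at most two blocked pairs.
\end{lemma}
\begin{proof}
Fix $v$ and choose a blocking set for each blocked pair $vc$. Draw an arc from $c$ to $d$ if $d$ is in this set and $vd$ is blocked. No arc ends at a point $d$ with $vd$ long, by our choice and Lemma~\ref{lem:rules}(i). So on a directed cycle all pairs are diagonals.

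Suppose that $c\to d\to x$ are consecutive arcs of a directed cycle, given by $vc\times ad$ and $vd\times xy$. Two quadrangles with different diagonals at $v$, where the second diagonal is a side of the first quadrangle, do not form a book. By Lemma~\ref{lem:nofan} they share only two points. Hence $V=\{v,a,c,d,x,y\}$, and the next arc comes from $vx\times ac$. But $vx\times ac$ and $vc\times ad$ form a fan.

Thus the digraph is acyclic. If it had at least three vertices, we could order three of them as required in Corollary~\ref{cor:ear}, and $Q$ would lie in $\cC$.
\end{proof}

\subsection{Completing the proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Proposition~\ref{prop:nec}, it remains to refute the existence of the rigid form $Q\in\cA\setminus\cC$.

Let $G$ be the graph of blocked pairs. It has at most six edges by Lemma~\ref{lem:degree}, and no edge is both long and a diagonal. Each quadrangle is a pair of disjoint edges of $G$. For $q=0,1,2$ we get $l\le6,4,3$, respectively, contradicting $3q+2l\ge14$. If $q=3$, then $l\ge3$, so there are only three diagonals and they are pairwise disjoint. Then every pair lies in a quadrangle and $l=0$, a contradiction. Therefore
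\begin{equation}\label{eq:q}
q\ge5,\qquad\text{or}\qquad q=4\text{ and }l\ge1 .
\end{equation}
The graph $G$ is contained in a $5$-cycle, in the disjoint union of a $4$-cycle and an edge, in a $6$-cycle, or in two disjoint triangles. If $e_1,e_2,e_3,e_4$ are consecutive edges of a path, then $e_1\times e_3$ and $e_2\times e_4$ do not both hold, as they would form a fan.

\medskip\noindent
Case 1: a $5$-cycle. The last remark gives $q\le2$.

\medskip\noindent
Case 2: a $4$-cycle and an edge $ab$. There are five possible quadrangles: four with diagonal $ab$, and the vertex set of the $4$-cycle. Any four of them contain all five edges, so $l=0$ and $q=5$. By Lemma~\ref{lem:count}(iii), the rank is at most $10+3<14$.

\medskip\noindent
Case 3: a $6$-cycle $1,2,\dots,6$. Put $e_i=\{i,i+1\}$. The possible quadrangles are $S_i:e_i\times e_{i+2}$, with $i$ modulo $6$, and $T_i:e_i\times e_{i+3}$, with $i$ modulo $3$. If all three $T_i$ occur, then $l=0$. So by \eqref{eq:q} at least two $S_i$ occur, and their indices are not consecutive.

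Suppose that $S_1$ and $S_3$ occur. By Lemma~\ref{lem:rules}(ii), $T_1$ does not occur, since it would form a book with $S_1$ while $345$ lies in $S_3$. Likewise $T_2$ does not occur, since it would form a book with $S_3$ while $234$ lies in $S_1$. If $S_5$ also occurs, then $T_3$ is excluded in the same way. So $q\le3$.

Up to symmetry, then, the $S_i$ that occur are exactly $S_1$ and $S_4$. They contain all six edges, so $l=0$ and all three $T_i$ occur. Lemma~\ref{lem:count}(iii) applies to $S_1,S_4,T_1,T_3$, which have the common side $14$. The rank is again at most $13$.

\medskip\noindent
Case 4: two triangles $abf$ and $cde$. Let $\Gamma$ be the bipartite graph whose vertices are the six sides of these triangles and whose edges are the quadrangles. Long pairs are isolated vertices of $\Gamma$.

Suppose that $\Gamma$ contains a path with four edges. After renaming the points, this path is $ce,ab,cd,af,de$. Only $bf$ can be long, and a quadrangle containing $b$ and $f$ has $bf$ as a diagonal. So $bf$ is blocked by Lemma~\ref{lem:count}(i), and Lemma~\ref{lem:path} gives $Q\in\cC$.

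Suppose that $\Gamma$ is a forest without such a path. By \eqref{eq:q}, it is either a tree on five vertices together with an isolated vertex, or a tree on six vertices. In the first case the tree has a vertex of degree three, and by Lemma~\ref{lem:count}(iv) the rank is at most $8+3+2<14$. In the second case it has two adjacent vertices of degree three, say $ab$ and $cd$. Then $l=0$ and the pair $ef$ violates Lemma~\ref{lem:count}(i).

The remaining possibility is that $\Gamma$ has a $4$-cycle as a component, say on $ab,af$ and $cd,ce$. These quadrangles contribute at most $10$ to the rank. If $bf\times de$, then $l=0$ and the rank is at most $13$. So both $bf$ and $de$ are long.

The point $a$ is not between $b$ and $f$: taking for $m$ in \eqref{eq:F} the point of $[c,d]$ where it crosses $[a,b]$, we get $F_{cd}(b,f)<|ba|+|af|$. Similarly, $c$ is not between $d$ and $e$. Suppose that one of $d,e$ is between $b$ and $f$, and one of $b,f$ is between $d$ and $e$; say these are $d$ and $b$. In a $\CAT(0)$ model of these four points, $e,b,d,f$ lie in this order on a local geodesic. Then $ef$ is long, although it lies in a quadrangle. Hence $c$ is between $b$ and $f$, or $a$ is between $d$ and $e$. Up to exchanging the two triangles, Lemma~\ref{lem:grid} gives $Q\in\cC$.

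Every case leads to a contradiction, and so $\cA=\cC$.
\end{proof}

\begin{corollary}\label{cor:oct}
A six-point metric space that satisfies the octahedron comparison embeds isometrically into a $\CAT(0)$ space.
\end{corollary}
\begin{proof}
Let $(\lambda,\mu)$ be admissible, and extend its acute pairs to a perfect matching. Let $\tilde Q$ be the Euclidean form given by the comparison for this matching. Then $Q(\lambda)+Q(\mu)\ge\tilde Q(\lambda)+\tilde Q(\mu)\ge0$. So $Q\in\cA=\cC$.
\end{proof}

\begin{corollary}\label{cor:ineq}
A stress is nonnegative on $\cC$ if and only if it is a sum of at most fifteen Gram matrices of admissible planar families. The cone $\cC$ is semialgebraic.
\end{corollary}
\begin{proof}
The admissible Gram matrices of trace one form a compact set, so they generate a closed cone. By Theorem~\ref{thm:main} this cone is the dual of $\cC$, and Carath\'eodory's theorem gives the first claim. The second follows from the definition of $\cA$ and the Tarski--Seidenberg theorem.
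\end{proof}

\section{Conclusion}

We have characterized the six-point subsets of $\CAT(0)$ spaces by signed positive semidefinite stresses of rank at most two. For at most five points, rank one is enough.

The natural next case is that of seven points. Our gluing step relies on the simplicial models that exist for five points, whereas the six-point models found here include Sch\"onhardt polyhedra and cones with an additional apex. It is not clear what should replace Lemma~\ref{lem:ear} for them. Another question is the six-point problem for $\CAT(\kappa)$ spaces with $\kappa\ne0$, where the product construction that makes $\cC$ convex is not available.

\end{document}
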